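\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cok}{cok}

\begin{document}
\title{Equal Entropy Factors and Heteroclinic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when one irreducible shift of finite type is a factor of another of the same entropy. The answer consists of the known conditions on periodic points and dimension modules, together with a new condition on traces. The new condition is not redundant: an explicit pair of matrices, of sizes five and three, disproves Boyle's Equal Entropy Factors Conjecture. The conjecture does hold for mixing shifts when the target has a fixed point. Our method can be phrased as counting the heteroclinic points lying above a given one. For a resolving map this count can be made equal to one, and we construct more general factor maps which share this property.
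\end{abstract}

\maketitle

\section{Introduction}

A square matrix $A$ of non-negative integers is the adjacency matrix of a finite directed graph. The bi-infinite paths in this graph, with the left shift $\sigma$, form the shift of finite type (SFT) $\Sigma_A$. It is irreducible when $A$ is irreducible and mixing when $A$ is primitive, and its entropy is the logarithm of the spectral radius of $A$. We say that $\Sigma_B$ is a \emph{factor} of $\Sigma_A$ if there is a continuous, shift-commuting surjection from $\Sigma_A$ to $\Sigma_B$. Our general reference is \cite{LM}.

A left-infinite path ending at a vertex $x$ determines a local unstable set, made up of its continuations. A right-infinite path starting at $y$ likewise determines a local stable set. When the two paths are placed $n$ steps apart, these sets meet in $A^n_{xy}$ points, which are called \emph{heteroclinic}. A factor map is \emph{$u$-resolving} (or right closing) if it is injective on each unstable set, and \emph{$s$-resolving} (or left closing) if it is injective on each stable set.

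Killough and Putnam \cite{KP} recovered the Bowen measure, with its stable and unstable parts, by counting heteroclinic points. They passed from SFTs to Smale spaces by means of the following observation. Given an almost one-to-one $u$-resolving map, lift the unstable set to a single sheet and take the whole preimage of the stable set. Then each heteroclinic point has exactly one lift in the intersection.

A similar lifting property appears here in the problem of deciding when one irreducible SFT is a factor of another. An evident necessary condition is
\begin{equation}\label{per}
\tr B^n=0\ \Longrightarrow\ \tr A^n=0\qquad(n\geq1).
\end{equation}
Boyle \cite{B83} showed that it is sufficient when $\Sigma_B$ has strictly smaller entropy. At equal entropy, Marcus \cite{M} treated the case in which $\Sigma_B$ is a full shift. Ashley \cite{A}, building on work of Boyle, Marcus and Trow \cite{BMT}, determined when there is a \emph{resolving} factor map between mixing SFTs. For general factor maps, Kitchens, Marcus and Trow \cite{KMT} showed that the dimension module of $B$ must be a quotient of a closed submodule of that of $A$, and they studied the corresponding problem for high powers of the shifts. Boyle's Equal Entropy Factors Conjecture \cite[\S7]{B08} asserts that this condition and \eqref{per} together are sufficient.

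Our main result, Theorem \ref{main}, solves the equal entropy factor problem for mixing SFTs, and Theorem \ref{irred} extends it to irreducible ones. There is exactly one further obstruction, and it makes the conjecture false. Like the obstruction which Kim and Roush \cite{KR} used against the Williams Conjecture, it comes from the absence of points of small period. We know of no earlier solution. The tools are developed in Section 3 and the theorems are proved in Section 4.

\section{Main Results}

Matrices act on row vectors. For a $d\times d$ matrix $T$ over $\Z[t]$ we write $\cok T=\Z[t]^d/\Z[t]^dT$.

\begin{definition}
The \emph{dimension module} of a square integer matrix $A$ is $D_A=\cok(1-tA)$. A submodule $K$ is \emph{closed} if $D_A/K$ is torsion-free as a group. In that case $\tr_n(K)$ denotes the trace of $t^{-n}$ on $K\otimes\Q$. A \emph{flag} for $(A,B)$ is a pair of closed submodules $K\subset H\subset D_A$ with $H/K\cong D_B$.
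\end{definition}

\begin{remark}\label{basic}
\begin{itemize}
\item The module $D_A$ is the direct limit of $\Z^d$ under $A$, and $t^{-1}$ acts as $A$. For non-negative $A$ it is a conjugacy invariant of $\Sigma_A$ \cite[\S7.5]{LM}.
\item A flag exists precisely when $D_B$ is a quotient of a closed submodule of $D_A$.
\item A closed submodule is the direct limit of its preimage in $\Z^d$, which is an $A$-invariant direct summand. A flag therefore gives integer matrices $A_K$ and $A_Q$ with $K\cong D_{A_K}$, $D_A/H\cong D_{A_Q}$, $\tr_n(K)=\tr A_K^n$ and
\begin{equation}\label{det}
\det(1-tA)=\det(1-tA_K)\det(1-tB)\det(1-tA_Q).
\end{equation}
\end{itemize}
\end{remark}

\begin{thrm}\label{main}
Let $A$ and $B$ be primitive matrices with the same spectral radius. Then $\Sigma_B$ is a factor of $\Sigma_A$ if and only if \eqref{per} holds and there is a flag $K\subset H$ for $(A,B)$ such that
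\begin{equation}\label{new}
\tr B^n=0\ \Longrightarrow\ \tr_n(K)=0\qquad(n\geq1).
\end{equation}
\end{thrm}

When $\tr B>0$, both \eqref{per} and \eqref{new} are vacuous, and we obtain the conjectured statement.

\begin{cor}\label{fixed}
Let $A$ and $B$ be primitive with the same spectral radius, and suppose that $\Sigma_B$ has a fixed point. Then $\Sigma_B$ is a factor of $\Sigma_A$ if and only if $D_B$ is a quotient of a closed submodule of $D_A$.
\end{cor}

Without a fixed point, the conjecture can fail.

\begin{thrm}\label{counter}
The primitive matrices
\[
A=\begin{pmatrix}0&1&1&1&1\\0&0&3&1&1\\0&3&0&1&1\\1&0&0&0&1\\1&0&0&1&0\end{pmatrix},
\qquad
B=\begin{pmatrix}0&1&1\\1&0&3\\1&3&0\end{pmatrix}
\]
have the same spectral radius and satisfy \eqref{per}, and $D_B$ is a quotient of a closed submodule of $D_A$. Nevertheless, $\Sigma_B$ is not a factor of $\Sigma_A$.
\end{thrm}

Now let $A$ and $B$ be merely irreducible, with periods $I_A$ and $I_B$. Let $A_0$ and $B_0$ be irreducible components of $A^{I_A}$ and $B^{I_A}$, respectively. If $I_B$ divides $I_A$, both are primitive.

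\begin{thrm}\label{irred}
Let $A$ and $B$ be irreducible with the same spectral radius. Then $\Sigma_B$ is a factor of $\Sigma_A$ if and only if $I_B$ divides $I_A$ and the pair $(A_0,B_0)$ satisfies the conditions of Theorem \ref{main}.
\end{thrm}

\begin{remark}
It is tempting to prove sufficiency by composing two resolving maps, through an SFT with dimension module $H$ or $D_A/K$. However, these modules may have negative traces, and then there is no such SFT. Our construction does not need to realize either of them.
\end{remark}

\section{Factor Maps and Heteroclinic Points}

We begin with the necessary conditions. The existence of the flag is due to Kitchens, Marcus and Trow \cite{KMT}. The maximum principle used below goes back to Welch (see \cite{H}), and appears with eigenvector weights in \cite{F}. What matters for us is that the flag splits over the vertices of the target graph.

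\begin{prop}\label{nec}
Let $A$ and $B$ be primitive with the same spectral radius $\lambda$. If $\Sigma_B$ is a factor of $\Sigma_A$, then some flag for $(A,B)$ satisfies \eqref{new}.
\end{prop}

\begin{proof}
After replacing $A$ by a higher block presentation, the factor map comes from a graph homomorphism $\pi$. For a vertex $v$ of the graph of $B$, let $V_v=\Z^{\pi^{-1}(v)}$. For a path $w$ from $v$ to $v'$, let $A_w:V_v\to V_{v'}$ be the matrix whose $(x,y)$ entry is the number of lifts of $w$ from $x$ to $y$. This entry counts the heteroclinic points above a given heteroclinic point of $\Sigma_B$. Since the entropies agree, $\pi$ has no diamonds \cite[Thm.~8.1.16]{LM}, so every entry is $0$ or $1$.

Let $\mu_A$ and $\mu_B$ be positive right eigenvectors of $A$ and $B$. Their entries are the Bowen measures of the local unstable sets. For $\xi\in V_v$, put $m(\xi)=\xi\mu_A/\mu_B(v)$. From $A\mu_A=\lambda\mu_A$ we get
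\begin{equation}\label{mean}
m(\xi)=\sum_{e:v\to v'}\frac{\mu_B(v')}{\lambda\mu_B(v)}\,m(\xi A_e),
\end{equation}
where the sum is over the edges leaving $v$. The weights are positive and sum to $1$.

The rows of the matrices $A_w$ form a finite set, which is stable under the $A_e$. Let $m_0>0$ be the maximum of $m$ on this set. By \eqref{mean}, each $A_e$ takes maximizing rows to maximizing rows. By irreducibility, every $V_v$ contains one. Let $H_v$ be the intersection of $V_v$ with the rational span of its maximizing rows, and let $K_v=H_v\cap\ker m$. For an edge $e:v\to v'$ we have $H_vA_e\subset H_{v'}$, and $m(\xi A_e)=m(\xi)$ for $\xi\in H_v$.

The group $m(H_v)$ is a non-zero, finitely generated subgroup of $m_0\Q$, so it is infinite cyclic. It is contained in $m(H_{v'})$ for each edge $v\to v'$, so it does not depend on $v$. Hence the map induced by $A$ on $\bigoplus_v H_v/K_v$ is $B$. The direct limits of $\bigoplus K_v$ and $\bigoplus H_v$ therefore form a flag $K\subset H$. Finally,
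\[
\tr_n(K)=\sum_v\ \sum_{w:v\to v,\ |w|=n}\tr(A_w|K_v),
\]
and the sum is empty when $\tr B^n=0$.
\end{proof}

For the converse we describe the fibres of the maps to be constructed.

\begin{definition}
A \emph{box} is a finite set with two families of subsets, its \emph{$u$-sets} and \emph{$s$-sets}, obtained by the following rules.
\begin{enumerate}
\item A single point is a box, and is its own only $u$-set and only $s$-set.
\item The \emph{$u$-sum} of boxes $F_1,\dots,F_k$ is their disjoint union. A $u$-set is a $u$-set of one $F_i$, and an $s$-set is a union of $s$-sets, one from every $F_i$.
\item The \emph{$s$-sum} is defined in the same way with $u$ and $s$ exchanged.
\end{enumerate}
An \emph{automorphism} of a box is a permutation preserving both families.
\end{definition}

Rule (2) resembles the lifting rule of \cite{KP} for a $u$-resolving map, and rule (3) the one for an $s$-resolving map. Set systems of this kind, and the name, occur in the theory of codes \cite{Boe}.

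We regard a $u$-set $U$ as a row vector and an $s$-set $S$ as a column vector, so that $US=\#(U\cap S)$. For a box $F$, let $\sV=\Z^F$. Let $\sH$ be the subgroup generated by the $u$-sets, let $\sK$ be the subgroup generated by their differences, and put $\sQ=\sV/\sH$. Define groups $\sH^*$ and $\sK^*$ of column vectors in the same way from the $s$-sets.

\begin{lem}\label{box}
In any box the following hold.
\begin{enumerate}
\item Every point lies in a $u$-set and in an $s$-set, and $US=1$ for all $U$ and $S$.
\item Among integer vectors, $\sH$ and $\sK^*$ are each other's annihilators.
\end{enumerate}
In particular $\sQ$ is free, and pairing with any $s$-set identifies $\sH/\sK$ with $\Z$.
\end{lem}

\begin{proof}
Statement (1) follows by induction, and it gives $\sH/\sK\cong\Z$. Let $(2^*)$ be the statement that $\sK$ and $\sH^*$ are each other's annihilators. Assume (2). A row which annihilates $\sH^*$ lies in $\sH$, and hence in $\sK$. If a column $\eta$ annihilates $\sK$, then $k=U\eta$ is independent of $U$, so $\eta-kS\in\sK^*$ and $\eta\in\sH^*$. Thus (2) implies $(2^*)$, and by symmetry they are equivalent. For a $u$-sum, $\sH$ and $\sK^*$ are the direct sums of the corresponding groups of the summands, so (2) passes to $u$-sums. In the same way $(2^*)$ passes to $s$-sums.
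\end{proof}

\begin{definition}
Let $F$ and $F'$ be boxes. An $F\times F'$ matrix $P$ of non-negative integers is \emph{admissible} if $UPS=1$ for every $u$-set $U$ of $F$ and every $s$-set $S$ of $F'$.
\end{definition}

This is the requirement that a heteroclinic point have exactly one lift. By Lemma \ref{box}, a non-negative integer matrix is admissible if and only if it maps $\sH$ into $\sH'$ and $\sK$ into $\sK'$ and induces the identity on $\sH/\sK=\Z$. So products of admissible matrices are admissible. Automorphisms are admissible. So is each rank one matrix $SU$, and it induces zero on both $\sK$ and $\sQ$.

For an automorphism $P$ we write $\chi(P)=\big(\det(1-sP|\sK),\ \det(1-sP|\sQ)\big)$.

\begin{lem}\label{gadget}
Let $p,j\geq1$. There is a box with an automorphism for which $\chi=\big(\frac{1-s^p}{1-s},1\big)$. Any box with an automorphism can be enlarged so that $\chi$ is multiplied by any chosen one of
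\[
\text{\rm(a)}\ \big(1-s^j,\,1\big),\qquad
\text{\rm(b)}\ \Big(1-s^j,\,\frac{1-s^{jp}}{1-s^j}\Big),\qquad
\text{\rm(c)}\ \Big(\frac{1-s^{jp}}{1-s^j},\,1-s^j\Big).
\]
\end{lem}

\begin{proof}
For the first assertion, permute the $u$-sum of $p$ points cyclically. For (b), take the $u$-sum of the given box and $j$ copies of the $s$-sum of $p$ points. Permute the $jp$ new points in one cycle which permutes the copies cyclically. The determinant on $\sV$ is multiplied by $1-s^{jp}$, and that on $\sH$ by $1-s^j$. This gives (b), and (a) is the case $p=1$. For (c), exchange $u$ and $s$. Then $\sK$ gains as a direct summand the kernel of the map $\Z^{jp}\to\Z^j$ which sums over each copy.
\end{proof}

For the rest of this section, fix $0<r<1$. Let $\cA$ be the ring of power series in $t$ with integer coefficients and radius of convergence greater than $r$. For a matrix $X=\sum X_nt^n$ over $\cA$, put $\|X\|=\sum|X_n|r^n$, where $|X_n|$ is the sum of the absolute values of the entries. This norm is submultiplicative, and polynomial matrices are dense.

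Fix also a graph $G$ in which some vertices are \emph{marked}. Let $G^-$ be the subgraph induced on the unmarked vertices. We assume:
\begin{equation}\label{standing}
\parbox{0.85\textwidth}{$G^-$ is primitive, with spectral radius $\lambda_0>1/r$, and every marked vertex has an edge to $G^-$ and an edge from $G^-$.}
\end{equation}
Attach a box $F_v$ to each vertex $v$, with $F_v$ a single point when $v$ is unmarked. From now on $\sV,\sH,\sK,\sQ$ denote the direct sums, over all vertices, of the groups of these boxes.

We consider graphs on the same vertices whose edges $w$ are paths of $G$, of length $|w|\geq1$. An \emph{exit} is an edge from a marked vertex to an unmarked one, and an \emph{entrance} is an edge from an unmarked vertex to a marked one. To \emph{expand} an exit $w$ is to replace it by all the concatenations $ww'$, where $w'$ is an edge following $w$. To expand an entrance $w$ is to replace it by all the $w'w$.

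\begin{definition}
A \emph{cover} is a graph obtained from $G$ by finitely many expansions, with an admissible $F_v\times F_{v'}$ matrix $P_w$ on each edge $w:v\to v'$. Its \emph{matrix} is
\[
T=1-\sum_wt^{|w|}P_w,
\]
where $P_w$ is placed in the $(v,v')$ block. A \emph{set of ports} consists of one exit with matrix $S$ for each $s$-set $S$ at each marked vertex, and one entrance with matrix $U$ for each $u$-set $U$ at each marked vertex.
\end{definition}

\begin{remark}\label{expand}
\begin{itemize}
\item In any cover, the edges between unmarked vertices are those of $G^-$. Every bi-infinite path of $G$, and every path of $G$ between marked vertices, is a concatenation of edges of the cover. Each expansion preserves these properties.
\item We may expand an edge $w$ of a cover, giving each concatenation the product of the two matrices. This multiplies $T$ by $1+t^{|w|}P_w$, on the left for an exit and on the right for an entrance. This factor has inverse $1-t^{|w|}P_w$ and preserves $\sK[t]$ and $\sH[t]$. It induces the identity on $\sK[t]$ and $\sQ[t]$, because one end of $w$ is unmarked.
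\item The matrix $T$ induces maps $T_K$, $\Pi$ and $T_Q$ on $\sK[t]$, $(\sH/\sK)[t]$ and $\sQ[t]$. The map $\Pi$ does not depend on the choice of the $P_w$. By the previous item, $\cok\Pi\cong D_G$, the dimension module of the adjacency matrix of $G$.
\end{itemize}
\end{remark}

\begin{lem}\label{onto}
Suppose that a cover with matrix $T$ has a set of ports. Then there is an irreducible graph $\hat G$ such that $D_{\hat G}\cong\cok T$ and $\Sigma_G$ is a factor of $\Sigma_{\hat G}$.
\end{lem}

\begin{proof}
Start with the points of all the boxes as vertices. For each edge $w$ of the cover, join $x$ to $y$ by $P_w(x,y)$ new paths of length $|w|$, each mapped onto $w$. This defines $\hat G$ and a graph homomorphism to $G$. In $D_{\hat G}$, an interior vertex of a new path equals $t$ times its successor. Eliminating these generators leaves $\cok T$.

Every product of consecutive matrices $P_w$ is admissible, hence non-zero. So every finite path of the cover lifts to $\hat G$, and by compactness $\Sigma_{\hat G}\to\Sigma_G$ is onto. Finally, $\hat G$ contains $G^-$, and by Lemma \ref{box}(1) the ports join each point of each marked box to $G^-$ in both directions. Hence $\hat G$ is irreducible.
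\end{proof}

The next proposition allows us to make small changes of either sign in $T$ without losing non-negativity.

\begin{prop}\label{perturb}
Suppose that a cover with matrix $T$ has a set of ports. There is an $\epsilon>0$, depending only on $r$, $G$, the boxes and these ports, with the following property. Let $\Delta=\sum\Delta_nt^n$ be a matrix over $\Z[t]$ with $\|\Delta\|<\epsilon$.
\begin{enumerate}
\item If $\sH\Delta_n=0$ for all $n$, there is a cover with matrix $W(T-\Delta)$.
\item If $\sV\Delta_n\subset\sK$ for all $n$, there is a cover with matrix $(T-\Delta)W$.
\end{enumerate}
In both cases $W$ is a product of factors as in Remark \ref{expand}, and every edge outside the given set of ports survives with its matrix unchanged.
\end{prop}

\begin{proof}
(1) By Lemma \ref{box}(2), the group of integer matrices annihilating $\sH$ is generated by the matrices $(S'-S)e_x$. Here $S,S'$ are $s$-sets at a marked vertex $v$, and $e_x$ is the basis row of a point $x$ of any box $F_{v'}$. This generating set is closed under negation. So $\Delta_n$ is a sum of $m_n\leq C|\Delta_n|$ such terms, with $C$ depending only on the boxes.

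A \emph{candidate} for a term $(S'-S)e_x$ of $\Delta_n$ is a path of the cover from $v$ to $v'$, of total length $n$, of the following form. It begins with the port for $S$ and continues in $G^-$. If $v'$ is marked, it ends with the port for a fixed $u$-set $U$ containing $x$. If $v'$ is unmarked, we put $U=\{x\}$. The product of the matrices along a candidate is $SU$.

By the Perron--Frobenius theorem for $G^-$, there are constants $n_0,c,C'>0$ such that each term with $n\geq n_0$ has at least $c\lambda_0^n$ candidates, of which at most $C'\lambda_0^{n-k}$ begin with any given path of total length $k\leq n$. Take
\[
\epsilon=\min\{r^{n_0},\ c/(CC')\}.
\]
Since $\Delta$ has integer coefficients, $\Delta_n=0$ for $n<n_0$. Also
\[
\sum_{k\leq n}m_kC'\lambda_0^{n-k}\leq CC'\|\Delta\|\lambda_0^n<c\lambda_0^n .
\]
Working in order of increasing $n$, we can therefore choose a candidate for every term so that no chosen path is an initial segment of another.

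Now expand the proper initial segments of the chosen paths, shortest first. Each is an exit when its turn comes, and at the end every chosen path is a single edge. The matrix has become $WT$. The rows of $\Delta$ at unmarked vertices vanish, so $W\Delta=\Delta$. On each chosen edge, replace $SU$ by $SU+(S'-S)e_x$. This replaces column $x$, which was $S$, by $S'$. The new matrix is non-negative, and it is admissible because $S'-S$ annihilates every $u$-set. The resulting cover has matrix $WT-\Delta=W(T-\Delta)$.

(2) Reverse all paths and exchange $u$ and $s$. The generators are now $e_x^{\mathsf T}(U'-U)$, no chosen path is a final segment of another, and we expand entrances.
\end{proof}

We finish with two algebraic lemmas. The ring $\cA$ was studied by Harbater \cite{Ha}, and the device of making a series integral one coefficient at a time is borrowed from that subject. We also use P\'al's theorem \cite{P}: a continuous real function on $[-r,r]$ whose value at $0$ is an integer is a uniform limit of polynomials with integer coefficients.

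\begin{lem}\label{SL}
The group $SL_k(\cA)$ is generated by elementary matrices. Consequently $SL_k(\Z[t])$ is dense in it.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Let $Z\in SL_k(\cA)$. Since $SL_k(\Z)$ is generated by elementary matrices, we may assume $Z(0)=1$.

For $x\in[-r,r]$, the matrix $Z(x)$ is the ordered product of the matrices $Z(\frac jmx)Z(\frac{j-1}mx)^{-1}$, $1\leq j\leq m$. For large $m$ these are uniformly close to $1$. By Gaussian elimination, and the usual expression for $\mathrm{diag}(d,d^{-1})$ as a product of elementary matrices, each is a product of elementary matrices whose entries are continuous in $x$ and integral at $0$. Apply P\'al's theorem to these entries. After multiplying $Z$ by elementary matrices over $\Z[t]$, we may then assume that all entries of $Z-1$ have absolute value less than $1$ on $[-r,r]$. In particular, $f=Z_{11}$ satisfies $f(0)=1$, and its finitely many zeros in the disc $|t|\leq r$ are not real.

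At each such zero, some other entry of the first column is non-zero. Adding suitable integer multiples of rows $3,\dots,k$ to row $2$, we may assume that $g=Z_{21}$ vanishes at none of them. Choose branches of $\log g$ near these zeros, symmetrically under conjugation. By Hermite interpolation there is a real polynomial $h$, with $h(0)=0$, such that $(e^h-g)/f$ has no pole in the disc. Put
\[
u=\exp(h+f\phi),\qquad\phi=\sum_{n\geq1}\phi_nt^n .
\]
The coefficient of $t^n$ in $u$ is $\phi_n$ plus a function of $\phi_1,\dots,\phi_{n-1}$. We can thus choose $\phi_n\in[0,1)$ successively so that $u$ has integer coefficients. As $\phi$ converges for $|t|<1$ and $u(0)=1$, the series $u$ is a unit of $\cA$. The series $(u-g)/f$ has integer coefficients and no pole in the disc, so it belongs to $\cA$.

One row operation now makes $Z_{21}=u$, and a second makes $Z_{11}=1$. We clear the first row and column and apply the inductive hypothesis. Density follows on truncating the entries of the elementary factors.
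\end{proof}

\begin{lem}\label{ext}
Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of $\Z[t]$-modules. Let $T_1,T_2$ be square matrices over $\Z[t]$ with $\cok T_i\cong M_i$, and suppose that one of them is invertible over $\cA$. Then the polynomial matrices $X$ for which
\[
\cok\begin{pmatrix}T_2&X\\0&T_1\end{pmatrix}\cong M
\]
are dense among the polynomial matrices of their shape.
\end{lem}

\begin{proof}
Lift the generators of $M_2$ to $M$. Each row of $T_2$, evaluated on these lifts, gives an element of $M_1$. Let the corresponding row of $X$ express the negative of that element in the generators of $M_1$. The displayed cokernel then maps to $M$, and a diagram chase shows that this map is an isomorphism. For any polynomial matrix $Y$, row and column operations allow us to replace $X$ by $X+YT_1$ or by $X+T_2Y$. One of these two families is dense, since polynomial matrices are dense among matrices over $\cA$.
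\end{proof}

\section{Proof of Main Result}

We will construct a cover of $\Sigma_B$ with dimension module $D_A$, and then map $\Sigma_A$ onto it by a resolving map. We use the following published results.

\begin{thrm}[Ashley \cite{A}]\label{ashley}
Let $A$ and $B$ be primitive with the same spectral radius. If \eqref{per} holds and $D_B$ is a quotient of $D_A$, then there is a resolving factor map from $\Sigma_A$ to $\Sigma_B$.
\end{thrm}

\begin{thrm}[Krieger, Nasu; see {\cite[\S\S10.1--10.2]{LM}}]\label{mask}
Let $B$ be primitive and let $G_0$ be an irreducible graph. Suppose that $\Sigma_{G_0}$ has smaller entropy than $\Sigma_B$ and, for each $n$, at most as many periodic orbits of length $n$. Then $G_0$ is a subgraph of a primitive graph $G_1$ with $\Sigma_{G_1}$ conjugate to $\Sigma_B$.
\end{thrm}

The second statement combines Krieger's Embedding Theorem with Nasu's Masking Lemma.

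Through Proposition \ref{realize}, let $A$ and $B$ be primitive with spectral radius $\lambda>1$. Assume \eqref{per}, and fix a flag satisfying \eqref{new}. With $A_K$ and $A_Q$ as in Remark \ref{basic}, write
\[
\delta_K=\det(1-tA_K)=\prod_{n\geq1}(1-t^n)^{k_n},\qquad
\delta_Q=\det(1-tA_Q)=\prod_{n\geq1}(1-t^n)^{q_n},
\]
with integer exponents. We treat the small and the large $n$ separately, as Kim, Ormes and Roush \cite{KOR} did in realizing spectra by polynomial matrices.

By \eqref{det} and the Perron--Frobenius theorem, the spectral radii of $A_K$ and $A_Q$ are at most some $\rho$ with $1\leq\rho<\lambda$. Fix $r$ with $\rho<1/r<\lambda$. Then $\delta_K$ and $\delta_Q$ are units of $\cA$. Since $\tr A_K^n=\sum_{d\mid n}dk_d$, and similarly for $A_Q$, both $k_n$ and $q_n$ are $O(\rho^n)$.

If $\tr B^n=0$, then $\tr B^d=0$ for each $d\mid n$. By \eqref{per}, \eqref{new} and \eqref{det}, we then have $\tr A_K^d=\tr A_Q^d=0$. Therefore
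\begin{equation}\label{vanish}
\tr B^n=0\ \Longrightarrow\ k_n=q_n=0.
\end{equation}
Let $b_n$ be the number of periodic orbits of length $n$ in $\Sigma_B$, and put
\[
c_n=\min\{b_n,\ 1+|k_n+q_n|\}.
\]
By \eqref{det}, $\Sigma_A$ has $b_n+k_n+q_n$ orbits of length $n$. It follows that
\begin{equation}\label{pos}
c_n+k_n+q_n\geq0.
\end{equation}

We first choose a presentation of $\Sigma_B$. A \emph{return loop} is a closed path at a marked vertex whose interior vertices are unmarked.

\begin{lem}\label{graph}
For every sufficiently large $N$ there is a graph $G$, with marked vertices satisfying \eqref{standing} and with $\Sigma_G$ conjugate to $\Sigma_B$, and a set $\cL$ of return loops, such that the following hold.
\begin{enumerate}
\item There are two marked vertices $v_K,v_Q$, at each of which $\cL$ has at least $r^{-n}$ loops of length $n$ for every $n\geq N$.
\item At each other marked vertex $v$, the set $\cL$ has exactly one loop $\gamma_v$. These loops have length less than $N$, and exactly $c_n$ of them have length $n$ for each $n<N$.
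\item Some edge of $G^-$ lies on no loop of $\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $1/r<\alpha<\beta<\lambda$. Since $b_n\sim\lambda^n/n$, there is an $l$ such that $\alpha^l+4<\beta^l$ and $c_n+\beta^n\leq b_n$ for all $n\geq l$. Let $\Gamma$ consist of $\lceil\alpha^l\rceil$ cycles of length $l$ and one of length $l+1$, disjoint except for a common vertex $o$. It is primitive, with spectral radius at least $\alpha$. Add two edges $e_K,e_Q$ parallel to one edge of the longer cycle. There is an $N_0>l$ such that, for $n\geq N_0$, at least $r^{-n}$ closed paths of length $n$ consist of a path in $\Gamma$ followed by $e_K$. The same holds for $e_Q$.

Let $N\geq N_0$. For each $n<N$, add $c_n$ disjoint cycles of length $n$. At least one cycle is added, since $c_l\geq1$. In each added cycle choose an edge $e$. Add a new path of length $l'\geq l$ from the initial vertex of $e$ to $o$, and another from $o$ to the terminal vertex of $e$. Call these edges $e$, together with $e_K$ and $e_Q$, \emph{special}. The resulting graph $G_0$ is primitive, and remains so when the special edges are deleted.

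For large $l'$, the sum of $\beta^{-|w|}$ over the first returns $w$ to $o$ is at most $1$. By induction on $n$, there are then at most $\beta^n$ closed paths of length $n$ at $o$, and there are none for $0<n<l$. The only periodic orbits which miss $o$ are the added cycles. So Theorem \ref{mask} applies and gives $G_1\supset G_0$. Each special edge can be bypassed inside $G_0$, so $G_1$ also remains primitive when the special edges are deleted. What remains contains $\Gamma$.

Let $G$ be the in-splitting of $G_1$ which gives each special edge its own copy of its terminal vertex, and mark these copies. Then $G^-$ is $G_1$ with the special edges deleted, and \eqref{standing} holds. Let $\cL$ consist of the lifts of the added cycles and of the closed paths in the first paragraph. For (3), take an edge on one of the paths of length $l'$.
\end{proof}

\begin{prop}\label{realize}
There is an irreducible graph $\hat G$ such that $D_{\hat G}\cong D_A$ and $\Sigma_B$ is a factor of $\Sigma_{\hat G}$.
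\end{prop}

\begin{proof}
The sum $\sum(|k_n|+|q_n|)r^n$ is finite. We may therefore fix $N$ so large that Lemma \ref{graph} applies, that some $n<N$ has $b_n>0$, and that both $\prod_{n\geq N}(1-t^n)^{k_n}$ and $\prod_{n\geq N}(1-t^n)^{q_n}$ are within $1/2$ of $1$ in norm. Take $G$ and $\cL$ from that lemma.

\emph{Step 1: the boxes.} At $v_K$ take the $u$-sum of two points, for which $\sK\cong\Z$ and $\sQ=0$. At $v_Q$ take the $s$-sum of two points, for which $\sK=0$ and $\sQ\cong\Z$. In both cases the identity acts on this copy of $\Z$ as $1$, and the transposition as $-1$.

Let $p\geq N$ be large. At each other marked vertex $v$ we build a box with an automorphism $P_v$, using Lemma \ref{gadget} with $s=t^{|\gamma_v|}$. Start at every such vertex with $\chi=\big(\frac{1-s^p}{1-s},1\big)$. If $n<N$ and $\tr B^n>0$, some divisor $m$ of $n$ has $b_m\geq1$, and hence $c_m\geq1$. Choose a vertex with $|\gamma_v|=m$. There, with $j=n/m$, apply
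\begin{itemize}
\item operation (a) $c_n+k_n+q_n$ times, which is possible by \eqref{pos};
\item operation (b) $1+|q_n|$ times;
\item operation (c) $1+|q_n|+q_n$ times.
\end{itemize}
If $\tr B^n=0$, then $c_n=k_n=q_n=0$ by \eqref{vanish}, and nothing is needed. The product of all the pairs $\chi(P_v)$ is now
\[
(d_K,d_Q)=\Big(g_K\prod_{n<N}(1-t^n)^{k_n},\ \ g_Q\prod_{n<N}(1-t^n)^{q_n}\Big).
\]
Here $g_K$ and $g_Q$ are products of factors $1-t^{np}$, and the number of factors does not depend on $p$.

Define $f_K,f_Q\in t^N\cA$ by $1-f_K=\delta_K/d_K$ and $1-f_Q=\delta_Q/d_Q$. Fix $p$ so large that $\|f_K\|<1$ and $\|f_Q\|<1$, and that $p$ exceeds the sizes of $A_K$ and $A_Q$. The coefficients of $t^n$ in $f_K$ and $f_Q$ then have absolute value at most $r^{-n}$. The ranks of $\sK$ and $\sQ$ are at least $p$.

Fix a basis of $\sV$ adapted to $\sK\subset\sH$. It gives an equivalent norm on matrices, and we apply Proposition \ref{perturb} with that norm.

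\emph{Step 2: the ports.} Expand all exits of $G$ repeatedly, and then all entrances. By \eqref{standing}, this gives each marked vertex as many exits and entrances as we wish which contain the edge from Lemma \ref{graph}(3). Assign matrices to some of these so as to form three disjoint sets of ports. Let $\epsilon$ serve in Proposition \ref{perturb} for the first two sets. Note that $\epsilon$ is now fixed, however the cover is completed.

\emph{Step 3: the diagonal blocks.} On $\sK\otimes\cA$, consider
\[
T_K^\infty=(1-f_K)\oplus\bigoplus_{v}\big(1-t^{|\gamma_v|}P_v|\sK_v\big),
\]
the sum being over the marked vertices other than $v_K$ and $v_Q$. Its determinant is $\delta_K$. Let $R$ be the direct sum of $1-tA_K$ and an identity matrix, of the same size as $T_K^\infty$. Then $T_K^\infty R^{-1}$ is a matrix over $\cA$ of determinant $1$. By Lemma \ref{SL} there is a polynomial matrix $E$ of determinant $1$ such that $T_K^*=ER$ satisfies
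\[
\|T_K^*-T_K^\infty\|<\epsilon/4,\qquad\cok T_K^*\cong K.
\]
The matrix $T_K^*$ is invertible over $\cA$. Define $T_Q^\infty$ and $T_Q^*$ in the same way, so that $\cok T_Q^*\cong D_A/H$.

Choose $L$ so that the parts of $f_K$ and $f_Q$ of degree greater than $L$ have norm less than $\epsilon/4$. For $N\leq n\leq L$, select as many loops of $\cL$ of length $n$ at $v_K$ as the absolute value of the coefficient of $t^n$ in $f_K$. Lemma \ref{graph}(1) provides enough of them. Do the same at $v_Q$ for $f_Q$, and select all the $\gamma_v$ as well.

Each selected loop is a concatenation of edges of our graph, and by Step 2 none of these edges is a port. If there is more than one edge, the first is an exit, and we expand it. After finitely many such steps all the selected loops are edges, and the ports are intact.

Give $\gamma_v$ the matrix $P_v$. Give each selected loop at $v_K$ or $v_Q$ the identity or the transposition, according as the corresponding coefficient is positive or negative. Give each remaining edge which is not a port any matrix of the form $SU$. We obtain a cover with matrix $T$. Only the selected loops contribute to $T_K$ and $T_Q$, so
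\begin{equation}\label{close}
\|T_K-T_K^*\|<\epsilon/2,\qquad\|T_Q-T_Q^*\|<\epsilon/2.
\end{equation}

\emph{Step 4: the extensions.} In our basis,
\[
T=\begin{pmatrix}T_Q&*&*\\0&\Pi&Y\\0&0&T_K\end{pmatrix},\qquad\cok\Pi\cong D_B.
\]
Apply Lemma \ref{ext} to $0\to K\to H\to D_B\to0$. It gives $Y^*$ with
\[
\|Y-Y^*\|<\epsilon/2,\qquad\cok\begin{pmatrix}\Pi&Y^*\\0&T_K^*\end{pmatrix}\cong H.
\]
Replacing $Y$ and $T_K$ by $Y^*$ and $T_K^*$ changes $T$ by a matrix with range in $\sK[t]$, of norm less than $\epsilon$ by \eqref{close}. We apply Proposition \ref{perturb}(2) with the first set of ports. By Remark \ref{expand}, the new cover has a matrix of the form
\[
T'=\begin{pmatrix}T_Q&X\\0&T'_H\end{pmatrix},\qquad\cok T'_H\cong H,
\]
with the same block $T_Q$ as before.

Next apply Lemma \ref{ext} to $0\to H\to D_A\to D_A/H\to0$. It gives $X^*$ with
\[
\|X-X^*\|<\epsilon/2,\qquad\cok\begin{pmatrix}T_Q^*&X^*\\0&T'_H\end{pmatrix}\cong D_A.
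\]
This matrix differs from $T'$ by a matrix of norm less than $\epsilon$ which annihilates $\sH[t]$. Proposition \ref{perturb}(1), with the second set of ports, gives a cover whose matrix has cokernel $D_A$. The third set of ports is still present, so Lemma \ref{onto} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A factor map takes points fixed by $\sigma^n$ to points fixed by $\sigma^n$, which gives \eqref{per}. The flag is supplied by Proposition \ref{nec}.

For the converse, the case $\lambda=1$ is trivial, so let $\hat G$ be as in Proposition \ref{realize}. Its adjacency matrix has the same non-zero spectrum as $A$. It therefore has the same traces and, being irreducible, is primitive. By Theorem \ref{ashley}, $\Sigma_{\hat G}$ is a factor of $\Sigma_A$. Hence so is $\Sigma_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Both matrices are irreducible, with trace zero and with cycles of lengths $2$ and $3$. So they are primitive. Also $\tr B^n>0$ for $n\geq2$, which gives \eqref{per}.

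The columns $(0,-1,-1,1,1)^{\mathsf T}$, $(0,0,0,1,-1)^{\mathsf T}$ and $(0,1,-1,0,0)^{\mathsf T}$ are eigenvectors of $A$ for $1$, $-1$ and $-3$. The lattice $\{\xi\in\Z^5:\xi_2+\xi_3=\xi_4+\xi_5\}$ is thus an invariant direct summand. The map $\xi\mapsto(\xi_1,\xi_2,\xi_3)$ takes it onto $\Z^3$ and intertwines $A$ with $B$. Its kernel is generated by $e_4-e_5$, which has eigenvalue $-1$. Passing to direct limits gives a flag. The characteristic polynomial of $B$ is $(x^2-3x-2)(x+3)$, and that of $A$ is this times $x^2-1$. Both spectral radii equal $(3+\sqrt{17})/2$.

Suppose that $\Sigma_B$ is a factor of $\Sigma_A$. By Proposition \ref{nec}, some flag has $\tr_1(K)=0$. The eigenvalues on $K$ and on $D_A/H$, taken together, are $1$ and $-1$. So either $K=0$ or $H=D_A$.

Call a module \emph{split} if it is preserved by the spectral projection of $t^{-1}$ onto its $(-3)$-eigenspace. This property is invariant under isomorphism. For both $A$ and $B$ the projection is
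\[
\theta(\xi)=\tfrac12(\xi_2-\xi_3)(e_2-e_3).
\]
The module $D_B$ is not split, since $\theta(e_2)B^n=\frac12(-3)^n(e_2-e_3)$ is never integral.

If $K=0$, then $H$ is the direct limit of the lattice
\[
\{\xi\in\Z^5:\ \xi_4=\xi_5,\ \xi_2+\xi_3=2\xi_4\}.
\]
On this lattice $\xi_2-\xi_3$ is even, so $\theta$ preserves it and $H$ is split.

If $H=D_A$, then $K$ is the part of $D_A$ fixed by $A^2$. It contains $\kappa=(2,-1,-1,2,0)$, and
\[
\tfrac12(e_2-e_3)+\tfrac12\kappa=(1,0,-1,1,0)\in\Z^5.
\]
So $\theta$ preserves the image of $\Z^5$ in $D_A/K$, and $D_A/K$ is split. In both cases $H/K$ is not isomorphic to $D_B$, a contradiction.
\end{proof}

It remains to pass from the mixing case to the irreducible one.

\begin{proof}[Proof of Theorem \ref{irred}]
Let $X\subset\Sigma_A$ and $Y\subset\Sigma_B$ be clopen sets from the cyclic decompositions. If $I_B$ divides $I_A$, then $(X,\sigma^{I_A})$ and $(Y,\sigma^{I_A})$ are conjugate to $\Sigma_{A_0}$ and $\Sigma_{B_0}$.

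Let $\pi:\Sigma_A\to\Sigma_B$ be a factor map. Every period in $\Sigma_A$ is a multiple of $I_B$, so $I_B$ divides $I_A$. Since $(X,\sigma^{I_A})$ is mixing, its image lies in one set of the decomposition of $\Sigma_B$. After composing with a power of $\sigma$ we may assume $\pi(X)\subset Y$. Finitely many shifts of $\pi(X)$ cover $\Sigma_B$, so $\pi(X)$ has the same entropy under $\sigma^{I_A}$ as $Y$. A proper subshift of an irreducible SFT has smaller entropy \cite[Cor.~4.4.9]{LM}, so $\pi(X)=Y$.

Conversely, if $I_B$ divides $I_A$, a factor map $\pi_0:(X,\sigma^{I_A})\to(Y,\sigma^{I_A})$ extends to a factor map $\Sigma_A\to\Sigma_B$ by $\pi(\sigma^jx)=\sigma^j\pi_0(x)$, for $x\in X$ and $0\leq j<I_A$. The result now follows from Theorem \ref{main}.
\end{proof}

\end{document}
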